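# Cover decomposition below the greedy bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bollobás, Pritchard, Rothvoß and Scott proved that a hypergraph with edges of size at most $R$ and minimum degree $\delta$ splits into $\lfloor\delta/(\ln R+O(\ln\ln R))\rfloor$ covers. We improve the denominator to $\ln R-\omega(1)$, uniformly in $\delta$. It follows that the integrality gap of weighted set cover with sets of size at most $R$ lies below the harmonic number $H_R$ by an unbounded amount. We also settle the sensor cover question posed by those authors.

## 1. Introduction

A hypergraph $\mathcal H$ is a finite family of *sets* of *points*, with repeated sets allowed. Its *cover-decomposition number* $\mathrm{cd}(\mathcal H)$ is the largest $k$ for which the sets can be $k$-coloured so that every point lies in a set of every colour. Let $\lambda(R)$ be the infimum of the numbers $\lambda>0$ such that
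$$\mathrm{cd}(\mathcal H)\ge\lfloor\delta/\lambda\rfloor$$
whenever all sets have size at most $R$ and every point lies in at least $\delta$ sets.

### Previous results

Bollobás, Pritchard, Rothvoß and Scott [3] proved
$$(1-o(1))\ln R\le\lambda(R)\le\ln R+O(\ln\ln R).$$
This extended work of Feige, Halldórsson, Kortsarz and Srinivasan [8] on domatic numbers. To my knowledge it remains the best general bound, and it is the one used in recent work [6]. Finer results in the dual language of panchromatic colourings concern few colours. For example, [1] assumes $k<(\delta/(100\ln\delta))^{1/3}$.

There is a natural barrier to improvement. The number $\lambda(R)$ is at least the integrality gap of weighted set cover with sets of size at most $R$. The classical bound on that gap is the greedy bound $H_R=\ln R+0.577\ldots+o(1)$ of Lovász [11] and Chvátal [7]. The best approximation ratios I know of are also $H_R-O(1)$: they are $H_R-\Omega(\ln^2R/R)$ with weights [10], and $H_R-0.6402+o(1)$ without [9].

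### New results

**Theorem 1.** For every $g>0$ there is $R_0$ such that the following holds for all $R\ge R_0$ and all $\delta$. If $\mathcal H$ has sets of size at most $R$ and minimum degree at least $\delta$, then
$$\mathrm{cd}(\mathcal H)\ge\left\lfloor\frac{\delta}{\ln R-g}\right\rfloor .$$

The proof gives an extremely large $R_0$, so we also prove an explicit bound for all $R$. It already removes the $\ln\ln R$ term.

**Theorem 2.** Suppose $\mathcal H$ has sets of size at most $R$ and minimum degree at least $\delta$, where $\delta$ is a positive integer. If
$$\delta\ge(k-\tfrac12)\ln R+5k+9\ln\delta,$$
then $\mathrm{cd}(\mathcal H)\ge k$. In particular, $\lambda(R)\le\ln R+25$ for all $R\ge1$.

**Corollary 3.** The integrality gap of weighted set cover with sets of size at most $R$ is at most $\ln R-\omega(1)$.

A standard random construction (Section 6) limits further improvement. Altogether,
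$$\ln R-(1+o(1))\ln\ln R\ \le\ \lambda(R)\ \le\ \ln R-\omega(1).$$
Thus the second-order term is negative and unbounded. We do not determine its order of growth.

In the *sensor cover* problem, each set has a duration and may be switched on for one uninterrupted interval of that length. Let $\bar\delta$ be the minimum, over all points, of the total duration of the sets containing the point. In [3] it is shown that all points can be kept covered for time $\Omega(\bar\delta/R)$. The next theorem answers what that paper calls its major open problem.

**Theorem 4.** For $R\ge2$, every sensor cover instance with sets of size at most $R$ has a schedule that keeps all points covered for time $\Omega(\bar\delta/\ln R)$.

### Method and conventions

To prove Theorem 1 we colour most sets at random. We then repair almost all missing colours very cheaply, by recolouring rare sets that are unusually useful. Finding those sets in an arbitrary hypergraph is the main step (Section 3). Section 4 lets us treat all colours simultaneously. The remaining defects are repaired greedily from a small reserve. This last step, presented first, adapts the ordered-chain method of Pluhár [12]; see also [5, 1].

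Deleting a point from a set only makes our problems harder. As in [3], we use this *shrinking* to make degrees exact. We write $\ell=\ln R$.

We use the following standard form of the Lovász Local Lemma. Consider finitely many events determined by independent variables. Suppose that, for each event, the events sharing a variable with it (itself included) have total probability at most $1/4$. Then with positive probability none occurs.

## 2. Greedy completion

Suppose some sets have colours in $[k]$, and the others, called *reserve sets*, have distinct positions in $(0,1)$. A point *lacks* $c$ if it lies in no set of colour $c$.

A *pattern* of length $h$ consists of points $u_1,\dots,u_h$ (not necessarily distinct), colours $c_1<\dots<c_h$, and distinct sets $S_1,\dots,S_{h-1}$ with $u_i,u_{i+1}\in S_i$. It is a *chain* if:

- each $u_i$ lacks $c_i$;
- the $S_i$ are reserve sets with positions $x_1<\dots<x_{h-1}$;
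- no reserve set through $u_i$ has position in $(x_{i-1},x_i)$, where $x_0=0$ and $x_h=1$.

**Lemma 5.** If there is no chain, the colouring extends to one in which no point lacks a colour.

*Proof.* Process the reserve sets in order of position. Give each the smallest colour currently lacked by one of its points, or any colour if there is none.

Suppose $u$ lacks $c$ at the end. Then all reserve sets through $u$ received colours below $c$. If there are any, let $S$ be the last, and let $c'<c$ be its colour. Some $u'\in S$ lacked $c'$ just before $S$ was processed. Hence all earlier reserve sets through $u'$ received colours below $c'$. Repeat with the last of those, and continue until there is no earlier set. Read backwards, this is a chain. ∎

If each point lies in at most $D$ of the sets allowed as $S_i$, then at most $h\binom kh(DR)^{h-1}$ patterns of length $h$ contain a given point. Since $y^{h-1}/(h-1)!\le2^{h-1}e^{y/2}$, for $a,y\ge0$ we have
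$$\sum_{h=1}^k h\binom kh a^h\frac{y^{h-1}}{(h-1)!}\le ka(1+2a)^{k-1}e^{y/2}.\tag{1}$$

**Proof of Theorem 2.** Assume $k\ge2$ and shrink all degrees to $\delta$. Put
$$N=\delta-k,\qquad r=\tfrac43k+6\ln\delta,\qquad\rho=r/N,\qquad p=(1-\rho)/k.$$
The hypothesis gives $N\ge(k-\frac12)(\ell+2)+\frac32r$, so $\rho\le2/3$. Also
$$1-p=\Bigl(1-\frac1k\Bigr)\Bigl(1+\frac{\rho}{k-1}\Bigr)\le\exp\Bigl(-\frac{1-3\rho/2}{k-1/2}\Bigr).$$
Hence $a:=R(1-p)^N\le e^{-2}<1/6$.

Independently, let each set take each colour with probability $p$, or become a reserve set with probability $\rho$. Reserve sets get uniform positions.

Fix a pattern. Its sets $S_i$ are reserve sets in the right order with probability $\rho^{h-1}/(h-1)!$. Condition on their positions, and put $y_i=x_i-x_{i-1}$. For the pattern to be a chain, every other set must avoid an outcome of probability $p+\rho y_i$ for each $i$ such that it contains $u_i$. For a given set, these outcomes are disjoint. Each $u_i$ lies in at least $N$ other sets, and $1-\sum z_i\le\prod(1-z_i)$ for $z_i\in[0,1]$. So the pattern is a chain with probability at most
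$$\frac{\rho^{h-1}}{(h-1)!}\max_y\prod_i(1-p-\rho y_i)^N\le\frac{\rho^{h-1}}{(h-1)!}(1-p)^{hN}e^{-r}.$$

By (1), the chain events involving a given set have total probability at most
$$ka(1+2a)^{k-1}e^{\rho\delta/2-r}\le ka\,e^{2k/3-r/2}=ka\delta^{-3}.$$
Each event involves at most $k\delta$ sets. The Local Lemma and Lemma 5 give $\mathrm{cd}(\mathcal H)\ge k$.

For the last assertion take $\delta=\lceil k(\ell+25)\rceil$. Then $9\ln\delta\le9\ln(26k)+9\ell/26\le20k+\ell/2$ for $k\ge2$, so the hypothesis holds. ∎

## 3. Cheap repairs for one colour

In this section every point lies in exactly $n$ sets, and $0<t\le n$. Give each set $S$ an independent exponential clock of mean $n$. Let $\tau_S$ be its ringing time if that is at most $t$, and let $\tau_S=\infty$ otherwise.

Let $U$ consist of the points in no set that rings by time $t$. Thus $\mathbb P(u\in U)=e^{-t}$. Write $\mathbb P_u=\mathbb P(\,\cdot\mid u\in U)$. This conditioning simply switches off the clocks of the sets through $u$. Distances are measured in the graph that joins two points when they lie in a common set.

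The next lemma gives weights that are small on average, yet usually cover an uncovered point fractionally.

**Lemma 6.** Let $K\ge1$ and $0<\varepsilon<1$. There are $t_0$, a finite probability vector $(\pi_j)$, and positive integers $M_j,m_j$, all depending only on $K,\varepsilon$, with the following property. If $t\ge t_0$ and all sets have size at most $Ke^t$, there are functions $W_S^j(\tau)\in[0,M_j]$ such that, for every point $u$:

**(a)** The quantity $Y_u=\frac1n\sum_{S\ni u}\sum_j\pi_jW^j_S$ satisfies $\mathbb P_u(Y_u<1/2)\le12\varepsilon$.

**(b)** For each $j$, all but at most a fraction $\frac12(4M_j)^{-m_j}$ of the $n^{m_j}$ tuples $(S_1,\dots,S_{m_j})$ of sets through $u$ satisfy
$$\mathbb E\exp\Bigl(\frac1{\varepsilon m_j}\sum_iW^j_{S_i}\Bigr)\le3.$$

**(c)** For $S\ni u$, the function $W_S^j$ depends only on the clocks of sets containing a point within distance 5 of $u$.

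The idea is to stop the process at time $t-s$ and let each set bet on what happens next. If a set has $i$ nearly independent uncovered points, they all stay uncovered with probability about $e^{-si}$. A weight $e^{s(i-1)}$ placed on that event has mean about $e^{-s}$, but has mean about 1 given that one specified member stays uncovered. Strongly dependent points are handled by different bets. Averaging over many values of $s$ disposes of intermediate dependence.

### 3.1. Parameters

Let $\kappa(u,w)$ be the number of sets containing both $u$ and $w$, divided by $n$. Put
$$L=4Ke^{2/\varepsilon},\qquad\Lambda=L/\varepsilon,\qquad\gamma=\tfrac18e^{-2\Lambda/\varepsilon},\qquad b=\lceil2\Lambda/(\gamma\varepsilon)\rceil,\qquad\eta_0=1.$$
For $j=1,2,\dots$ choose
$$s_j,\quad m_j,\quad1/\alpha_j,\quad B_j,\quad1/\eta_j$$
in this order, each sufficiently large in terms of $K$, $\varepsilon$ and all earlier choices.

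Divide an initial segment of the indices into $b$ consecutive nonempty blocks, such that each block has at least $B_j$ members for every $j$ in an earlier block. Let $\pi$ give each block mass $1/b$, spread uniformly. Let $t_0$ be the largest $s_j$ used.

Until the end of Section 3.5 we fix $j$ and drop it from the notation, writing $\eta^+=\eta_{j-1}$. Constants in $O_s(\cdot)$ depend only on $s,K,\varepsilon$.

### 3.2. The weights

Call the process up to time $t-s$ the *past*. Let $V$ be the set of points uncovered at that time. Primes, as in $\mathbb P'$, $\mathbb E'$ and $\mathbb P'_u$, denote conditioning on the past. Under $\mathbb P'$, the sets meeting $V$ ring in $(t-s,t]$ independently, each with probability
$$q=1-e^{-s/n}\in[s/(2n),\,s/n].$$

Call $S$ *large* if $|S\cap V|>B$. Call $w\in V$ *crowded* if it lies in more than $\alpha n/2$ large sets. Let $V_0$ be the set of uncrowded points of $V$.

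Two points of $V_0$ are *adjacent* if $\kappa>\alpha$; in particular, each is adjacent to itself. Adjacent points share more than $\alpha n/2$ sets that are not large. So each point is adjacent to at most $2B/\alpha$ points. Two points are *linked* if they are joined by a walk of at most three adjacencies. Each point is linked to at most $\Delta=(2B/\alpha)^3$ points.

Define
$$Q_S=\{w\in S\cap V_0:\ \mathbb P'_w(|S\cap U|\le L)\ge\varepsilon\}.$$
For $A\subseteq Q_S$,
$$\varepsilon e^{-s}|A|\le\mathbb E'\bigl[|A\cap U|\,\mathbf 1_{|S\cap U|\le L}\bigr]\le L\,\mathbb P'(A\cap U\ne\emptyset).$$
Hence
$$\mathbb P'(A\cap U\neq\emptyset)\ge\frac{|A|}{\Lambda e^s},\qquad\text{and in particular}\qquad|Q_S|\le\Lambda e^s.\tag{2}$$

**The first part of the weight.** Let
$$Z_S=e^{-s}\sum_{T:\ t-s<\tau_T\le t}|T\cap Q_S|,$$
and let $D_S$ be the event that $Z_S\le\mathbb E'Z_S-s\gamma\eta^+/4$. Under $\mathbb P'$, and under $\mathbb P'_u$ for $u\in V$, the variance of $Z_S$ is at most $qe^{-2s}n|Q_S|^2\le s\Lambda^2$. By Chebyshev's inequality,
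$$\mathbb P'(D_S)\le\zeta:=\frac{16\Lambda^2}{s(\gamma\eta^+)^2}.$$
Conditioning on $u\in U$ lowers the mean of $Z_S$ by $qne^{-s}\sum_{w\in Q_S}\kappa(u,w)$. So Chebyshev's inequality also gives
$$\mathbb P'_u(D_S\text{ fails})\le\zeta\quad\text{if more than }\gamma e^s\text{ points }w\in Q_S\text{ have }\kappa(u,w)>\eta^+.\tag{3}$$
By the choice of $s$, we have $\zeta\le\min(\varepsilon,e^{-2/\varepsilon}/4)$. Put
$$F_S=\frac2\alpha\,\mathbf 1[S\text{ is large}]+\mathbf 1\bigl[\,|S\cap U|>L\text{ or }D_S\text{ holds}\bigr].$$
Markov's inequality and the choice of $B$ give
$$\mathbb Ee^{2F_S/\varepsilon}\le1+e^{2/\varepsilon}\Bigl(\frac KL+\zeta\Bigr)+e^{(4/\alpha+2)/\varepsilon}\frac{Ke^s}B\le2.\tag{4}$$

**The second part of the weight.** Let $Q_S^*$ consist of those $w\in Q_S$ for which:

- (i) at most $2\gamma e^s$ points $w'\in Q_S$, counting $w$ itself, have $\kappa(w,w')>\eta$;
- (ii) no point $w'\in S$ linked to $w$ has $\kappa(w,w')\le\eta$.

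By (i), greedy colouring in a fixed order partitions $Q_S^*$ into at most $2\gamma e^s$ nonempty *classes*, within which distinct points have $\kappa\le\eta$. By (ii), distinct points of a class are not linked. The classes are determined by the past.

For $w\in Q_S$, let $I_{S,w}$ be the indicator that $w\in U$ and at most $L$ points of $Q_S\cap U$ are adjacent to $w$. The definition of $Q_S$ gives $\varepsilon e^{-s}\le\mathbb E'I_{S,w}\le e^{-s}$. Put
$$X_{S,w}=\frac{I_{S,w}}{\mathbb E'I_{S,w}},\qquad G_S=e^{-s}\sum_{A\text{ a class of }S}\ \prod_{w\in A}X_{S,w},\qquad W_S=F_S+G_S.$$
By (2), $G_S\le M_*:=(e^s/\varepsilon)^{\Lambda e^s}$. We take $M=\lceil M_*+2/\alpha+1\rceil$.

For $S\ni u$, the construction uses only the clocks of sets meeting $S$ and the membership in $V$ of points within distance 5 of $u$. This proves (c).

### 3.3. Averaging over the sets through a point

Fix $u$. Given the past, call a tuple $(S_1,\dots,S_m)$ of sets through $u$ *generic* if, for each $i$, each class of $S_i$ has at most one point linked to a point of
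$$\{u\}\cup\bigcup_{i'\ne i}Q_{S_{i'}}.$$

Fix all entries except $S_i$. At most $m\Lambda e^s\Delta$ points are linked to the displayed set. If the condition fails at $i$, then $S_i$ contains a pair of these points with $\kappa\le\eta$. Each such pair lies in at most $\eta n$ sets. So, for every past, the fraction of tuples that are not generic is at most
$$\xi:=m(m\Lambda e^s\Delta)^2\eta.\tag{5}$$
Since $\eta$ is chosen last, $\xi$ is as small as we wish.

Now fix a past and a generic tuple. In each class of each $S_i$ choose a *root*: the linked point just described if there is one, and any point otherwise. Put
$$\widetilde G_i=e^{-s}\sum_{w\text{ a root of }S_i}X_{S_i,w}\in[0,M_*],\qquad\mathcal E=\Bigl|\frac1m\sum_i(G_{S_i}-\widetilde G_i)\Bigr|.$$
We claim that
$$\mathbb E'\mathcal E^2=O_s(1/m+\alpha).\tag{6}$$

First suppose that $A,A'\subseteq V_0$ have size $O_s(1)$ and that no point of $A$ is adjacent to a point of $A'$. The probability that some set meeting both rings in $(t-s,t]$ is at most $\alpha s|A||A'|$. Given that none does, $U\cap A$ and $U\cap A'$ are independent. So functions of these two intersections that are bounded by $O_s(1)$ have covariance $O_s(\alpha)$.

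Take $i\ne i'$ and put $\Phi=G_{S_{i'}}-\widetilde G_{i'}$, which is a function of $U\cap Q_{S_{i'}}$. Let $A$ be a class of $S_i$ with root $w_0$. A point $w\in A\setminus\{w_0\}$ is linked neither to $Q_{S_{i'}}$ nor to another point of $A$. Each $X_{S_i,w}$ has mean 1 and depends only on which neighbours of $w$ in $Q_{S_i}$ lie in $U$. We can therefore remove the non-root factors one at a time, obtaining
$$\mathbb E'\Bigl[\Phi\prod_{w\in A}X_{S_i,w}\Bigr]=\mathbb E'[\Phi X_{S_i,w_0}]+O_s(\alpha).$$
Summing over the classes gives $\mathbb E'[\Phi\,(G_{S_i}-\widetilde G_i)]=O_s(\alpha)$. The diagonal terms contribute at most $M_*^2/m$ to $\mathbb E'\mathcal E^2$. This proves (6).

### 3.4. Proof of (b)

Keep the past and the generic tuple fixed. Consider the roots $w$ of $S_i$ with $I_{S_i,w}=1$. There are at least $\varepsilon\widetilde G_i$ of them, and each is adjacent to at most $L$ of them, itself included. So some set $J\subseteq U$ of pairwise non-adjacent roots satisfies $\widetilde G_i\le\Lambda|J|$.

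For any fixed set $J$ of pairwise non-adjacent roots of $S_i$, the choice of $\alpha$ gives
$$\mathbb P'(J\subseteq U)\le e^{-s|J|+s\alpha|J|^2}\le\tfrac32e^{-s|J|}.$$
Summing over $J$, we get
$$\mathbb E'e^{2\widetilde G_i/\varepsilon}\le\tfrac32\bigl(1+e^{2\Lambda/\varepsilon-s}\bigr)^{2\gamma e^s}\le\tfrac32e^{1/4}<2.$$
By convexity, the same bound holds for the average of the $\widetilde G_i$. The function $e^{2x/\varepsilon}$ has Lipschitz constant $O_s(1)$ on $[0,M_*]$. So (6) and the choice of $m,\alpha$ give
$$\mathbb E'\exp\Bigl(\frac2{\varepsilon m}\sum_iG_{S_i}\Bigr)\le3.$$

Now let the past vary. By (5) and Markov's inequality, all but at most a fraction
$$\xi e^{2M_*/\varepsilon}\le\tfrac12(4M)^{-m}$$
of the tuples are generic with probability at least $1-e^{-2M_*/\varepsilon}$. For these tuples, $\mathbb E\exp(\frac2{\varepsilon m}\sum_iG_{S_i})\le4$. Combining this with (4), by convexity and Cauchy–Schwarz, bounds the expectation in (b) by $\sqrt8<3$.

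### 3.5. Proof of (a)

If $u$ is crowded, then $\frac1n\sum_{S\ni u}F_S\ge1$.

Call $S\ni u$ *useless* if $u\in U\cap V_0$, $F_S=0$ and $u\notin Q_S^*$. Suppose that $u\in U\cap V_0$ and that $S_i$ is an entry of a generic tuple which is not useless. Then either $F_{S_i}\ge1$, or $u$ is a root of $S_i$ with $I_{S_i,u}=1$. In both cases $F_{S_i}+\widetilde G_i\ge1$.

By (6), generic tuples satisfy $\mathbb E'_u\mathcal E\le e^s\mathbb E'\mathcal E\le\varepsilon$. Also $\xi\le\varepsilon$. Averaging over all tuples gives
$$\mathbb E_u\Bigl(1-\frac1n\sum_{S\ni u}W_S\Bigr)_+\le2\varepsilon+\frac1n\sum_{S\ni u}\mathbb P_u(S\text{ is useless}).\tag{7}$$

If $S$ is useless, one of the following four cases occurs.

1. $u\in V_0\setminus Q_S$ and $|S\cap U|\le L$. This has $\mathbb P_u$-probability at most $\varepsilon$, by the definition of $Q_S$.
2. Condition (ii) fails for $u$. For every past, this happens for at most a fraction $\Delta\eta\le\varepsilon$ of the sets through $u$.
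3. More than $\gamma e^s$ points $w\in Q_S$ have $\kappa(u,w)>\eta^+$, and $D_S$ fails. This has $\mathbb P_u$-probability at most $\varepsilon$, by (3).
4. $S$ is not large, and more than $\gamma e^s$ points $w\in Q_S$ have $\eta<\kappa(u,w)\le\eta^+$.

For the last case we restore the index $j$. Define the event
$$E_j=\bigl\{|S\cap U|\le B_j,\text{ and some }w\in S\cap U\text{ has }\eta_j<\kappa(u,w)\le\eta_{j-1}\bigr\}.$$
Case 4 is determined by the past. When it holds, (2) gives $\mathbb P'_u(E_j)\ge\gamma/\Lambda$, because switching off clocks only enlarges $U$. So case 4 has $\mathbb P_u$-probability at most $(\Lambda/\gamma)\mathbb P_u(E_j)$.

In every outcome,
$$\sum_j\pi_j\mathbf 1_{E_j}\le2/b.$$
Indeed, let $j$ be the first index for which $E_j$ holds. The intervals $(\eta_i,\eta_{i-1}]$ are disjoint, so at most $|S\cap U|\le B_j$ of the events hold. The block containing $j$ contributes at most $1/b$, and each index in a later block has mass at most $1/(bB_j)$.

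Thus the $\pi$-average probability of case 4 is at most $2\Lambda/(\gamma b)\le\varepsilon$. Averaging (7) over $j$ gives $\mathbb E_u(1-Y_u)_+\le6\varepsilon$. Markov's inequality gives (a), which completes the proof of Lemma 6. ∎

## 4. Decoupling the colours

The colour classes of a random colouring are dependent, and our weights are not monotone. We handle this with an inequality of Brascamp–Lieb type, similar in spirit to that of Carlen, Lieb and Loss [4].

Give each set $T$ a uniform colour $\chi(T)\in[k]$ and a real mark from a fixed distribution, all independently. Let $\tau_T^c$ be the mark if $\chi(T)=c$, and $\infty$ otherwise. Given numbers $v_{T,c}\in(0,1]$, let $\mu_c$ be the product law in which coordinate $T$ is a random mark with probability $v_{T,c}/k$, and is $\infty$ otherwise.

**Lemma 7.** For $k\ge11$ and bounded measurable functions $f_c\ge0$,
$$\mathbb E\Bigl[\prod_Tv_{T,\chi(T)}\prod_cf_c(\tau^c)\Bigr]\le\exp\Bigl(-\frac1k\sum_{T,c}(1-v_{T,c})\Bigr)\prod_c\|f_c\|_{L^2(\mu_c)}.$$

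*Proof.* It suffices to treat a single set $T$. The general case follows by integrating out one set at a time, replacing each $f_c$ by its $L^2$ norm in that coordinate.

By continuity and scaling, assume $f_c(\infty)=1$. Let $a_c$ be the mean of $f_c$ at a random mark. Put $p_c=v_{T,c}/k$ and $y_c=p_c(a_c-1)\ge-p_c$. Then
$$\|f_c\|^2\ge1-p_c+p_ca_c^2\ge1+2y_c+11y_c^2.$$
For $y\le1$ we have $e^{2y}\le1+2y+5y^2$. For $y>1$ we have $(1+ey)^2\le1+2y+11y^2$, since $e^2+2e-2<11$. So $\|f_c\|\ge e^{y_c}$ if $y_c\le1$, and $\|f_c\|\ge1+ey_c$ otherwise.

Put $x=\sum_cp_c+\sum_{y_c\le1}y_c\ge0$. The left side of the lemma equals
$$x+\sum_{y_c>1}y_c\le e^{x-1}\prod_{y_c>1}(1+ey_c)\le e^{\sum_cp_c-1}\prod_c\|f_c\|.\qquad∎$$

## 5. Proof of Theorem 1

Assume $g\ge1$, and let $R$ be large in terms of $g$. By shrinking, it suffices to find $k\ge2$ disjoint covers when all degrees equal $\delta=\lceil k(\ell-g)\rceil\le k\ell$.

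If $k\le\ell/(4g+20)$, then $k(g+5)+9\ln\delta\le\ell/4+18\ln\ell\le\ell/2$, and Theorem 2 applies.

So assume $k>\ell/(4g+20)$. In particular, $k$ is large. There is an integer $C=C(g)\ge12$ such that
$$d:=Ck\ge100\ln(\delta R).$$
Put $K=e^{g+3C}$. Choose $\theta>0$ sufficiently small in terms of $C$ and $K$, and put $\varepsilon=\theta^3$. All constants in Lemma 6 now depend only on $g$.

### Step 1: the reserve

Select each set for the reserve independently with probability $2d/\delta$. By Chernoff's bounds, a given point lies in between $d$ and $3d$ reserve sets except with probability at most $2e^{-d/6}$. By the Local Lemma, we can fix a reserve for which this holds at every point.

Shrink so that each point lies in exactly $d$ reserve sets and exactly $n=\delta-3d$ other sets, called *main sets*. Then
$$R\le Ke^{n/k}.\tag{8}$$

### Step 2: a random colouring

Put $t=-n\ln(1-1/k)$, so that $n/k\le t\le n$. By (8), Lemma 6 applies to the main sets.

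Colour the main sets uniformly and independently. Give each a mark distributed as an exponential variable of mean $n$, conditioned to be at most $t$. Each $\tau^c$ then has the law of $\tau$ in Section 3.

Call a main set $S$ *$j$-overloaded* if $\sum_cW_S^j(\tau^c)>\theta^2k$. Let $O_u$ be the event that, for some $j$, more than $n/(4M_j)$ main sets through $u$ are $j$-overloaded.

Fix $j$ and a tuple satisfying the inequality in Lemma 6(b). Apply Lemma 7 with all $v_{T,c}=1$ and
$$f_c=\exp\Bigl(\frac1{2\varepsilon m_j}\sum_iW^j_{S_i}\Bigr).$$
By Markov's inequality, all entries of the tuple are $j$-overloaded with probability at most $3^{k/2}e^{-k/(2\theta)}$.

If $j$ witnesses $O_u$, then at least a fraction $\frac12(4M_j)^{-m_j}$ of all tuples both satisfy the inequality in (b) and consist of $j$-overloaded sets. Therefore, as $\theta$ is small and $k$ is large,
$$\mathbb P(O_u)\le\sum_j2(4M_j)^{m_j}\bigl(\sqrt3\,e^{-1/(2\theta)}\bigr)^k\le e^{-d}.\tag{9}$$

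### Step 3: recolouring

Using fresh independent randomness for each main set $T$, recolour it with colour $c$ with probability
$$r_{T,c}=\frac1{\theta n}\sum_j\pi_jW_T^j(\tau^c)\,\mathbf 1[T\text{ is not }j\text{-overloaded}].$$
With the remaining probability it keeps its colour. This is well defined, since $\sum_cr_{T,c}\le\sigma:=\theta k/n\le1/2$.

**Claim.** For any points $u_1,\dots,u_h$ and distinct colours $c_1,\dots,c_h$,
$$\mathbb P(\text{no }O_{u_i}\text{ holds, and each }u_i\text{ lacks }c_i\text{ after recolouring})\le R^{-h}.\tag{10}$$

*Proof.* For a main set $T$, let $\Gamma_T=\{c_i:u_i\in T\}$. Put $v_{T,c}=2\sigma$ for $c\in\Gamma_T$, and $v_{T,c}=1$ otherwise. Given Step 2, the final colour of $T$ avoids $\Gamma_T$ with probability at most
$$v_{T,\chi(T)}\exp\Bigl(-\sum_{c\in\Gamma_T}r_{T,c}\Bigr).$$
This is clear if $\chi(T)\notin\Gamma_T$. Otherwise $T$ must be recoloured, which has probability at most $\sigma\le2\sigma e^{-\sigma}$.

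If $O_{u_i}$ fails, the overloaded terms contribute at most $1/4$ to $Y_{u_i}(\tau^{c_i})$. Thus
$$\sum_{T\ni u_i}r_{T,c_i}\ge\bigl(Y_{u_i}(\tau^{c_i})-\tfrac14\bigr)_+/\theta.$$
Apply Lemma 7 with $f_{c_i}=\exp(-(Y_{u_i}-\frac14)_+/\theta)$, and with $f_c=1$ for all other colours. The probability in (10) is at most
$$\prod_{i=1}^h e^{-n/k+2\theta}\|f_{c_i}\|_{L^2(\mu_{c_i})}.$$

Under $\mu_{c_i}$, the probability that some set through $u_i$ has a finite coordinate is at most $2\sigma n/k=2\theta$. Given that none does, the law is $\mathbb P_{u_i}$. So Lemma 6(a) gives
$$\|f_{c_i}\|^2\le2\theta+12\varepsilon+e^{-1/(2\theta)}.$$
For small $\theta$, each factor in the product is therefore at most $e^{-n/k}/K$. By (8) this is at most $1/R$. ∎

### Step 4: completion

Give the reserve sets independent uniform positions. The bad events are:

- the events $O_u$;
- for each pattern whose sets $S_i$ are reserve sets, the event that it is a chain after recolouring and no $O_{u_i}$ holds.

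As in Section 2, the conditions on positions for a pattern of length $h$ hold with probability at most $e^{-(d-k)}/(h-1)!$. They are independent of the event in (10). By (1), the pattern events containing a given point have total probability at most
$$e^{k-d}\sum_hh\binom kh\frac{(dR)^{h-1}R^{-h}}{(h-1)!}\le k3^{k-1}e^{k-d/2}\le e^{3k-d/2}\le e^{-d/4}.$$

Regard all the randomness attached to one set as one variable. At most $(\delta R)^5$ points lie within distance 5 of any point. So, by Lemma 6(c), each bad event involves at most $k\delta(\delta R)^5$ variables. Likewise, each variable is involved only in events that name one of at most $R(\delta R)^5$ points. Using (9), the sum in the Local Lemma is at most
$$k(\delta R)^{11}(e^{-d}+e^{-d/4})\le\tfrac14.$$
Hence some outcome has no bad event, and so has no chain. Lemma 5 completes the proof. ∎

## 6. Set cover, and the limit of improvement

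**Proof of Corollary 3.** Let $x$ be a rational optimal fractional cover, of cost $z$. For a common denominator $D$, take $Dx_S$ copies of each set $S$. The resulting hypergraph has minimum degree at least $D$ and total cost $Dz$. For $R\ge R_0(g)$, Theorem 1 splits it into $\lfloor D/(\ell-g)\rfloor$ covers. Taking the cheapest and letting $D\to\infty$ shows that some cover costs at most $(\ell-g)z$. ∎

**The lower bound on $\lambda(R)$.** This is the usual random construction (compare [2, 3]), with the second-order term retained. Put
$$a=\lceil\ell\rceil,\qquad x=\ell-\ln\ell-2\ln\ln\ell,\qquad h=\lfloor ax\rfloor.$$
Take $a^4$ sets and $\lfloor aR/2\rfloor$ points. Independently place each point in a uniformly random family of $a^3$ sets. By Chernoff's bound, all sets have size at most $R$ with probability $1-o(1)$.

A fixed family of $h$ sets misses a given point with probability at least
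$$\Bigl(1-\frac{a^3}{a^4-h}\Bigr)^h=\Omega(e^{-x})=\Omega\Bigl(\frac{\ell\ln^2\ell}R\Bigr).$$
So the expected number of covers of size $h$ is at most $a^{4h}\exp(-\Omega(a\ell\ln^2\ell))=o(1)$. Hence there is an example with sets of size at most $R$ in which every cover has more than $ax$ sets.

Taking $D$ copies of each set gives $\delta=Da^3$ and $\mathrm{cd}\le Da^4/(ax)=\delta/x$. Letting $D\to\infty$ gives $\lambda(R)\ge x$.

## 7. Sensor cover: proof of Theorem 4

We may assume that $R$ is large. Rescale time so that $\bar\delta=80\ell$. We will keep all points covered throughout $[0,1]$.

Start all sets of duration at least 1 at time 0, and delete their points. Round the other durations down to powers of two. A set of duration $2^{-i}$ has *level* $i$, and will occupy one of the $2^i$ dyadic cells of that length in $[0,1]$. Call it *long* if $2^i\le R^6$, and *short* otherwise.

Each point has total duration at least $20\ell$ in sets of one of the two kinds. By shrinking, assume that it lies only in sets of that kind, with total duration between $20\ell$ and $R$. We treat the two kinds separately.

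**Long sets.** Place each in an independent uniformly random cell of its level. A union bound over the finest cells shows that a given point fails to be covered throughout with probability at most $R^6e^{-20\ell}=R^{-14}$. The point lies in at most $R^7$ sets, so this event shares variables with at most $R^8$ events. The Local Lemma applies.

**Short sets.** Process the levels in increasing order. At level $i$, each set independently does one of the following:

- with probability $1/2$, it is placed in a uniformly random cell;
- for each of its points, with probability $1/(2R)$, it is donated to that point (donation is the device used in [3]);
- otherwise it is unused.

For a point $u$, let $\mu$ be the measure of its uncovered time before this level. Let $y$ be the total duration of its sets of level $i$. Let $X$ be its uncovered measure after the random placements, minus the total duration donated to it. Then
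$$\mathbb EX\le\mu e^{-y/2}-\frac y{2R}.$$
The variable $X$ depends on at most $R2^i$ choices, and each can change it by at most $2^{-i}$. Since $R<2^{i/6}$, McDiarmid's bounded differences inequality gives
$$\mathbb P(X>\mathbb EX+2^{-i/3})\le\exp(-2\cdot2^{i/3}/R)\le\exp(-2^{i/6}).$$
Each of these events shares variables with at most $R^22^i\le4^i$ events. By the Local Lemma, we can avoid them all.

Each point now places its donated sets on its uncovered cells. Its uncovered time is a union of cells of level $i$, so its new uncovered measure satisfies $\mu'\le\max(X,0)$. If $\mu'>0$, then
$$\mu'+\frac1R\le\Bigl(\mu+\frac1R\Bigr)e^{-y/2}+2^{-i/3}.$$
If some point still had positive uncovered measure after the last level, iterating this inequality would give
$$\frac1R\le2e^{-10\ell}+\sum_{2^i>R^6}2^{-i/3}\le2R^{-10}+5R^{-2}.$$
This is false for large $R$. So every cell is covered at every point. ∎
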